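\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\uq}{\mathcal{U}_q}
\newcommand{\ph}{\varphi}
\newcommand{\tr}{\triangleright}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Quantum symmetric spaces and the modular double]
{The Plancherel theorem for quasi-split quantum symmetric spaces
and the modular double of $\uq(\g)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every quasi-split quantum symmetric pair with $|q|=1$ we realize the
regular representation of the modular double of $\uq(\g)$ on the
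corresponding symmetric space. We prove that it is a direct integral of
positive representations over the restricted Weyl chamber, with Lebesgue
measure and multiplicity one. The intertwiner is an infinite product of
hyperbolic gamma functions.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to decompose the regular representation of the
modular double of $\uq(\g)$ on a noncompact quantum symmetric space. We do
this for every simple Lie algebra $\g$ and every quasi-split symmetric pair.

Harmonic analysis on quantum symmetric spaces began with Koornwinder's
twisted primitive elements \cite{Koo}. For compact real forms it was extended
to higher rank by Noumi \cite{Nou} and Letzter \cite{Let1}, \cite{Let2}, who
replaced these elements by coideal subalgebras. Koelink and Stokman \cite{KS}
treated the noncompact form $\mathfrak{su}(1,1)$. The split real form requires
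$|q|=1$. For this case van de Bult \cite{vdB} showed that one should work with
Faddeev's modular double \cite{Fad}, and he obtained Ruijsenaars'
hypergeometric function as a spherical function of
$\uq(\mathfrak{sl}_2(\R))$. Groenevelt and Ledoux \cite{GL} have recently
obtained unitary transforms in several variables from tensor powers of the
same representations.

In higher rank the principal series of the modular double consists of the
positive representations $\mc P_\nu$ of Frenkel and Ip \cite{FI}, \cite{Ip2},
\cite{Ip3}. Tensor products were decomposed by Ponsot and Teschner \cite{PT}
for $\mathfrak{sl}_2$, and by Schrader and Shapiro \cite{SS1}, \cite{SS2} for
$\mathfrak{sl}_n$. Ip \cite{Ip1} proved a Peter--Weyl theorem in rank one, and
Haar measures for the classical types are studied in \cite{DJM}. Coideal
subalgebras have been embedded in quantum tori by Song \cite{Song}. We know of
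no Plancherel theorem at $|q|=1$ for a symmetric space $G/K$ of rank greater
than one with $G$ simple.

A quasi-split pair is determined by a diagram automorphism $\tau$ with
$\tau^2=1$. The choice $\tau=1$ gives the split pairs, such as $SL_n/SO_n$ and
$E_8/SO_{16}$. The other choices give, for instance, the middle Grassmannians.
We construct a Hilbert space $L^2_q(G/K)$ on which both the modular double and
Letzter's coordinate algebra $\mc O_q(G/K)$ act. Our main result,
Theorem \ref{thmain}, is an isomorphism
\[
L^2_q(G/K)\simeq\int_{\fa^\tau_+}^{\oplus}\mc P_\nu\,d\nu
\]
of representations of the modular double. Here $\fa^\tau_+$ is the cone of
$\tau$-invariant vectors in the open Weyl chamber. In particular there is no
discrete or residual spectrum. For $\mathfrak{sl}_2$ the statement comes down
to Kashaev's spectral theorem \cite{Kas}.

The proofs in \cite{Kas}, \cite{PT}, \cite{SS1} rest on explicit
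eigenfunctions, which are not available here. Instead we use a finite product
of hyperbolic gamma functions modelled on the quasi $K$-matrix of \cite{BW},
\cite{BK}, and we iterate it. The limit is an analytic counterpart of the
infinite product in \cite{ABRR}. Its convergence is a problem in scattering
theory. Conservation laws show that the total interaction is finite. We then
compare the iteration with free motion in a Weyl chamber, using Kato's method
of smooth perturbations \cite{Kato} in the spirit of Lavine's work on
repulsive potentials \cite{Lav}. We do not treat pairs that are not
quasi-split, and we do not compute spherical functions in higher rank.

The paper is organized as follows. Sections \ref{sec2} and \ref{sec3} collect
what we need about the hyperbolic gamma function and about positive
representations. In Section \ref{sec4} we construct $L^2_q(G/K)$ and relate it
to the coideal subalgebra. The iteration and its conservation laws are the
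subject of Section \ref{sec5}, and the Plancherel theorem is proved in Section
\ref{sec6}. The appendices contain an identity in rank two and the convergence
proof.

\subsection{Notational conventions}
The simple roots $\alpha_i$ $(i\in I)$ of $\g$ span a Euclidean space $\fa$.
We put $d_i=(\alpha_i,\alpha_i)$, with $d_i=2$ for short roots. The longest
Weyl group element $w_0$ has length $N$, and $\alpha_{i^*}=-w_0\alpha_i$. We
fix $\hbar>0$ and write $q^c=e^{\pi i\hbar c}$ and $q_i=q^{d_i/2}$. In an
ordered product the later factors stand to the left. The letters $C$ and $c$
in estimates denote positive constants which may change from line to line.

\section{The hyperbolic gamma function}\label{sec2}

For $m>0$ we define
\[
L_m(x)=\int_\R\frac{\log(1+e^{x+\hbar my/2})}{4\cosh^2(y/2)}\,dy,\qquad
\ph_m(x)=\exp\Big(\frac{i}{\pi\hbar m}\int_{-\infty}^xL_m(y)\,dy\Big).
\]
Then $\ph_m(x)=\Phi_b(x/2\pi b)$, where $b^2=\hbar m/2$ and $\Phi_b$ is
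Faddeev's quantum dilogarithm. Up to a Gaussian factor and inversion, this is
the hyperbolic gamma function of \cite{Rui}. We omit $m$ when it is clear from
the context.

The function $L$ is positive and increasing, and it inherits the first bound
below from $\log(1+e^x)$. It is log-concave, being a convolution of
log-concave functions. With $\gamma=L'(0)/L(0)$ we therefore have, for real
$x$ and $y$,
\begin{equation}\label{eqest}
L(x+y)\le e^{|y|}L(x),\qquad L(x)\le Ce^{\gamma x},\qquad
|\ph(x)-1|\le C\min(1,L(x)).
\end{equation}

Let $\omega$ be a skew form on a finite dimensional real vector space
$\Lambda$. A \emph{Weyl system} of $\Lambda$ assigns to each $v\in\Lambda$ a
self-adjoint operator, again written $v$, such that
\[
e^{iu}e^{iv}=e^{\pi i\hbar\omega(u,v)/2}e^{i(u+v)}.
\]
An irreducible Weyl system is determined by its values on the radical of
$\omega$. It has a Schr\"odinger model, whose Schwartz space $\mc S$ is
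preserved by the unitary operators $\ph_m(x)$, $x\in\Lambda$. On $\mc S$ we
have
\begin{equation}\label{eqkick}
\ph_m(x)^{-1}\,v\,\ph_m(x)=v+\frac{\omega(v,x)}{m}L_m(x).
\end{equation}

Finite sums of the exponentials $e^v$ form a quantum torus, with
$e^ue^v=q^{-\omega(u,v)/2}e^{u+v}$. Conjugation $A\mapsto\ph_m(x)^{-1}A\ph_m(x)$
fixes $e^v$ if $\omega(v,x)=0$, and it acts by
\begin{equation}\label{eqsum}
e^v\mapsto e^v+e^{v+x}\quad\text{if }\omega(v,x)=m,\qquad
e^v+e^{v+x}\mapsto e^v\quad\text{if }\omega(v,x)=-m.
\end{equation}
As usual in this subject, a sum of exponentials is given a self-adjoint
meaning by conjugating it to a single exponential with these rules.

For $\omega(v,x)=m$ we have the pentagon and hexagon identities
\begin{align}
\ph_m(x)^{-1}\ph_m(v)\ph_m(x)&=\ph_m(v+x)\,\ph_m(v),\label{eqpent}\\
\ph_m(x)^{-1}\ph_{2m}(2v)\ph_m(x)
 &=\ph_{2m}(2v+2x)\,\ph_m(2v+x)\,\ph_{2m}(2v).\label{eqhex}
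\end{align}
They are the dilogarithm identities of cluster types $A_2$ and $B_2$, see
\cite{FG2}, \cite{KN}.

\section{The modular double of $\uq(\g)$}\label{sec3}

We use rescaled generators $e_i,f_i,K_i^{\pm1}$ of $\uq=\uq(\g)$. The $K_i$
commute, the quantum Serre relations hold, and
\begin{equation}\label{equq}
\begin{gathered}
K_ie_j=q^{(\alpha_i,\alpha_j)}e_jK_i,\qquad
K_if_j=q^{-(\alpha_i,\alpha_j)}f_jK_i,\\
[e_i,f_j]=\delta_{ij}(q_i-q_i^{-1})(K_i^{-1}-K_i).
\end{gathered}
\end{equation}
The $K_i$ are group-like, $\Delta e_i=e_i\otimes1+K_i\otimes e_i$, and
$\Delta f_i=f_i\otimes K_i^{-1}+1\otimes f_i$. In a positive representation
the generators are positive self-adjoint operators. Their powers with exponent
$2/(\hbar d_i)$ generate the second half of the modular double. Hence a
unitary operator that intertwines $e_i,f_i,K_i$ intertwines the whole modular
double.

We now recall the cluster model of these representations from \cite{FG1},
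\cite{SS3}, \cite{Ip4}, \cite{GS}. The results that we quote are labelled
(F1)--(F4).

A \emph{chain} of type $(i_1,\dots,i_l)$ is a Weyl system $t=(t_1,\dots,t_l)$
with $\omega(t_a,t_b)=(\alpha_{i_a},\alpha_{i_b})$ for $a<b$. We call $i_a$
the colour of $t_a$. A \emph{difference} is a linear combination of vectors
$t_a-t_b$ with $i_a=i_b$. Repeated use of \eqref{eqsum} defines the Feigin
generators
\[
E_j(t)=\sum_{a:\,i_a=j}e^{t_a}=e^{\ell_j(t)}.
\]
If $u$ commutes with all differences, then repeated use of \eqref{eqpent}
gives
\begin{equation}\label{eqprod}
\prod_{a:\,i_a=j}\ph_{d_j}(u+t_a)=\ph_{d_j}\big(u+\ell_j(t)\big).
\end{equation}

\medskip\noindent\textbf{(F1)} \emph{A braid move on a segment of the word
produces a new chain, by a sequence of cluster mutations. In the segment the
new operators are $A^{-1}\mu_aA$. Here $\mu_a$ is the sum of an old letter of
the right colour and a difference, and $A$ is a product of factors
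$\ph(x)^{\pm1}$ in which the $x$ are differences. Only letters of the segment
are involved, and the operators $E_j$ are unchanged.}
\medskip

To a reduced word for $w_0$ belongs a space with basis $t_1,\dots,t_N$ and
$h_j,Y_j$ $(j\in I)$. Here $t$ is a chain, the $h_j$ commute with each other
and with all $Y_k$, and $\omega(t_a,h_j)=(\alpha_{i_a},\alpha_j)$. If
$s_{i_1}\cdots s_{i_{a-1}}\alpha_{i_a}=\alpha_j$, then we say that $Y_j$
\emph{sits at} $a$, and $\omega(Y_j,t_a)=d_{i_a}$. Otherwise
$\omega(Y_j,t_a)=0$. Thus some $Y_j$ sits at the first letter and some $Y_j$
at the last. We do not need the values $\omega(Y_j,Y_k)$.

\medskip\noindent\textbf{(F2)} \emph{Braid moves extend to Weyl systems of
these spaces. They fix $h_j$, and they replace $Y_j$ by $A^{-1}(Y_j+x)A$ for
some difference $x$.}
\medskip

Take two reduced words for $w_0$, with commuting systems $(t',h',Y')$ and
$(t'',h'',Y'')$. Put $n=2N$, and extend the concatenation of the two words to
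an $n$-periodic sequence $(i_a)_{a\in\Z}$. Define $h_j=h_j'+h_j''$ and
\[
p_a=t'_a,\qquad p_{N+a}=h'_{i_{N+a}}+t''_a\quad(1\le a\le N),\qquad
p_{a+n}=p_a+2h_{i_a}\quad(a\in\Z).
\]
For $\lambda=\sum c_j\alpha_j$ we write $h(\lambda)=\sum c_jh_j$. Let $\Lambda$
be the span of all $p_a$, $Y_j'$ and $Y_j''$. We have
\begin{equation}\label{eqform}
\omega(p_a,p_b)=(\alpha_{i_a},\alpha_{i_b})\quad(0<b-a<n),\qquad
\omega(p_a,h(\lambda))=(\alpha_{i_a},\lambda).
\end{equation}
So any $n$ consecutive $p_a$ form a chain. A vector $Y$ sitting at $c$
commutes with the $h_j$, and $\omega(Y,p_b)$ equals $d_{i_c}$ for
$b\equiv c\bmod n$ and vanishes otherwise.

The subspace $\Lambda_0$ of vectors commuting with all $h_j$ is spanned by the
differences and the $Y$'s. It is the space of logarithmic cluster coordinates
of a punctured disc with two marked points, with both triangles read from the
puncture.

Let $c=1$ or $c=N+1$, and choose the words so that $i_{c-1}=i_c=i$. Let $Y$
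and $Y^-$ sit at $c$ and $c-1$, and put $x=p_c-p_{c-1}$. Define
\begin{equation}\label{eqgap}
X^{(c)}_i=e^Y+e^{Y+x}=\ph_{d_i}(x)^{-1}e^Y\ph_{d_i}(x),\qquad
K^{(c)}_i=e^{Y+x+Y^-}.
\end{equation}
We set $e_i^\circ=X_i^{(1)}$, $K_i=K_i^{(1)}$, $f_i=X_{i^*}^{(N+1)}$ and
$K_i'=K_{i^*}^{(N+1)}$.

\medskip\noindent\textbf{(F3)} \emph{These operators do not depend on the
choice of words. For any choice they are elements of the quantum torus, and
$K_i$, $K_i'$ are single exponentials. The radical of $\Lambda_0$ is spanned
by the vectors $h_j$ and $\log K_jK_j'$. In the irreducible Weyl system of
$\Lambda_0$ with $K_jK_j'=1$ and $h(\lambda)=-(\nu,\lambda)$, the operators
$e_i^\circ,f_i,K_i$ form the positive representation $\mc P_\nu$.}
\medskip

This fixes our normalization of the parameter $\nu\in\fa$. By \eqref{eqform}
and \eqref{eqgap}, $K_j$ and $K_j'$ commute with all $p_a$. Hence the radical
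of $\Lambda$ is spanned by the vectors $\log K_jK_j'$. Modulo the $p_a$ these
vectors equal $2(Y_j'+Y''_{j^*})$, so the radical meets the span of the $p_a$
trivially.

Finally, if the first word starts with $j$, we put $y_j=e^{Y_j'}$ and
$k_j=Y_j'+p_1$.

\medskip\noindent\textbf{(F4)} \emph{The elements $y_j$ of the quantum torus
and the vectors $k_j$ do not depend on the choice of words. If $q$ is not a
root of unity, then the $y_j$ generate a copy of the positive part $\uq^+$
\textup{(}cf.\ \cite{Ber}\textup{)}. The $k_j$ commute with each other, and}
\[
e^{k_i}y_j=q^{(\alpha_i,\alpha_j)}y_je^{k_i},\qquad
[y_j,f_i]=\delta_{ij}(q_i-q_i^{-1})K_i'.
\]

\section{Coideal subalgebras and the symmetric space}\label{sec4}

Fix a diagram automorphism $\tau$ with $\tau^2=1$, and let $\fa^\tau$ be its
fixed space in $\fa$. The quasi-split coideal subalgebra \cite{Let1},
\cite{Kolb} is generated by the elements $K_iK_{\tau i}^{-1}$ and
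\[
B_i=e_i+q^{(\alpha_i,\alpha_{\tau i})/2}K_if_{\tau i}.
\]
For $\mathfrak{sl}_2$ this is one of the twisted primitive elements used in
\cite{vdB}. The coordinate algebra $\mc O_q(G/K)$ consists of those matrix
coefficients of finite dimensional modules of type $1$ which vanish on all
$B_i\,\uq$ and $(K_iK_{\tau i}^{-1}-1)\,\uq$. It is a module algebra under
right translation.

Let $\Lambda^\tau\subset\Lambda$ be the subspace of vectors commuting with all
$h_j-h_{\tau j}$.

\begin{defi}
The space $L^2_q(G/K)$ is the Hilbert space $\mc H$ of the irreducible Weyl
system of $\Lambda^\tau$ with $K_jK_j'=1$ and $h_j=h_{\tau j}$. The generators
$f_i$ and $K_i$ act as in Section \ref{sec3}, and
\begin{equation}\label{eqe}
e_i=e_i^\circ+q^{(\alpha_i,\alpha_{\tau i})/2}\,e^{k_i}E_{\tau i}(p_1,\dots,p_n).
\end{equation}
\end{defi}

The self-adjoint meaning of \eqref{eqe} is given in Lemma \ref{leme}. The
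Schr\"odinger model of $\mc H$ has $N+\dim\fa^\tau=\dim G/K$ variables.
Diagonalizing $h$ gives
\begin{equation}\label{eqfree}
\mc H=\int_{\fa^\tau}^\oplus\mc P_\nu\,d\nu\qquad
\text{under the operators }e_i^\circ,f_i,K_i .
\end{equation}
Thus the problem is to understand the effect of the second term in
\eqref{eqe}.

If $\tau\ne1$, then a single $p_a$ need not act on $\mc H$. It acts in the
irreducible Weyl system of $\Lambda$ with $K_jK_j'=1$, of which $\mc H$ is the
fibre at $h_j-h_{\tau j}=0$. A finite product of dilogarithms in vectors of
$\Lambda^\tau$ depends strongly continuously on the fibre. Identities between
such products therefore pass to $\mc H$, and we use this without further
comment.

The following proposition justifies the definition. It is not needed for the
spectral analysis.

\begin{prop}\label{propO}
Suppose that $q$ is not a root of unity. Then $\mc O_q(G/K)$ embeds in the
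quantum torus of $\Lambda^\tau$, in such a way that right translation becomes
the adjoint action of $e_i,f_i,K_i$.
\end{prop}

\begin{proof}
Inserting the definition of $k_j$ in \eqref{eqform} shows that
$\omega(k_j,p_b)=(\alpha_j,\alpha_{i_b})$ for $1\le b\le n$, and that
$\omega(k_j,h_i)=(\alpha_j,\alpha_i)$. Hence $k_i$ commutes with $f_j$. So
does $E_{\tau i}(p_1,\dots,p_n)$. Indeed, for words adapted to $f_j$ only the
terms $e^{p_N}+e^{p_{N+1}}=\ph(x)^{-1}e^{p_N}\ph(x)$ need attention, and $p_N$
commutes with the vector $Y$ in \eqref{eqgap}.

It follows that $e_i,f_i,K_i$ satisfy \eqref{equq}. So the Hopf algebra
$\widetilde{\mc U}$ defined without Serre relations acts on the quantum torus
by
\[
K_i\tr\xi=K_i\xi K_i^{-1},\qquad e_i\tr\xi=e_i\xi-(K_i\tr\xi)e_i,\qquad
f_i\tr\xi=[f_i,\xi]K_i .
\]

For a $\tau$-invariant weight $\lambda=\sum c_j\alpha_j$ put
$z_\lambda=\exp(\sum c_jk_j)$. Let $\mc A$ be the algebra generated by the
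$y_j$ and the $z_\lambda$. We compute the action on these generators.

Choose the second word to end with $i$. Then $e_i^\circ=y_i+e^{k_i+2h_i-p_n}$
and $K_i=e^{k_i+2h_i-p_n+Y^-}$. The vectors $2h_i-p_n$ and $Y^-$ commute with
$y_j$, and their pairings with $k_j$ are $-(\alpha_i,\alpha_j)$ and $0$. So
$y_j$ and $z_\lambda$ have weights $\alpha_j$ and $\lambda$, and the second
term of $e_i^\circ$ drops out of $e_i\tr y_j$ and $e_i\tr z_\lambda$. The last
term of \eqref{eqe} drops out of $e_i\tr z_\lambda$ because
$\tau\lambda=\lambda$. Taking the first word to start with $j$, we see that
$[E_k(p_1,\dots,p_n),y_j]=\delta_{kj}(q_j-q_j^{-1})e^{k_j}$. Together with
(F4) this gives
\begin{align*}
e_i\tr y_j&=y_iy_j-q^{(\alpha_i,\alpha_j)}y_jy_i
 +\delta_{j,\tau i}\,q^{(\alpha_i,\alpha_{\tau i})/2}(q_i-q_i^{-1})\,
 z_{\alpha_i+\alpha_{\tau i}},\\
e_i\tr z_\lambda&=(1-q^{2(\alpha_i,\lambda)})\,y_iz_\lambda,\qquad
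f_i\tr y_j=-\delta_{ij}(q_i-q_i^{-1}),\qquad f_i\tr z_\lambda=0 .
\end{align*}
Thus $\mc A$ is a module algebra.

Let $\varepsilon$ be the character of $\mc A$ with $\varepsilon(y_j)=0$ and
$\varepsilon(z_\lambda)=1$. It is invariant under $K_iK_{\tau i}^{-1}$, and
$\varepsilon(B_i\tr\xi)=0$ for all $\xi\in\mc A$. For $\xi=y_jz_\lambda$ the
latter follows from the formulas above. In every other degree in the $y_j$,
both terms of $B_i$ give zero. Hence $\xi\mapsto\varepsilon(\,\cdot\tr\xi)$ is
an equivariant algebra map from $\mc A$ to the functionals on
$\widetilde{\mc U}$ that vanish on all $B_i\widetilde{\mc U}$ and
$(K_iK_{\tau i}^{-1}-1)\widetilde{\mc U}$.

By induction on the degree in the $e_i$, such a functional is determined by
its restriction to the subalgebra generated by the $K_i^{\pm1}$ and $f_i$. The
$f_i$ act on $\uq^+\subset\mc A$ as the standard skew derivations, which
identify $\uq^+$ with the graded dual of $\uq^-$ \cite[Chapter 1]{Lus}. The
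$z_\lambda$ supply the characters of the Cartan part attached to
$\tau$-invariant weights. Therefore our map is injective, and its image
contains $\mc O_q(G/K)$.
\end{proof}

\section{The quasi $K$-matrix and its conservation laws}\label{sec5}

For a chain $t$ we define
\[
\X(t)=\prod_{a\le b,\ i_b=\tau i_a}\ph_m(t_a+t_b),
\]
in lexicographic order of $(a,b)$. Here $m=2d_{i_a}$ if $a=b$, and
$m=d_{i_a}$ otherwise. This operator plays the role of the quasi $K$-matrix.

\begin{lemma}\label{lemX}
A braid move changes $\X(t)$ only by a scalar, if the move involves all
letters of $t$.
\end{lemma}

The proof is in Appendix \ref{appA}. For $a\in\Z$ we define the \emph{sweep}
\[
\sigma_a=\prod_{a\le b\le a+n,\ i_b=\tau i_a}\ph_m(p_a+p_b),
\]
in order of increasing $b$. Now $m=2d_{i_a}$ if $b=a$ or $b=a+n$, and
$m=d_{i_a}$ otherwise. All vectors $p_a+p_b$ that occur lie in $\Lambda^\tau$.
For an interval $J=[u,v]$ of integers we put
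$\Theta J=\sigma_v\cdots\sigma_u$.

\begin{lemma}\label{lemfact}
Let $J$ be an interval of at most $n$ integers, and let $p_J$ be the
corresponding chain. Let $p_J+h$ be the chain $(p_a+h_{i_a})_{a\in J}$. Then
\begin{equation}\label{eqfact}
\Theta J=\X(p_J+h)\;\prod_b\ph\big(p_b+\ell_{\tau i_b}(p_J)\big)\;\X(p_J),
\end{equation}
where $b$ runs over the integers between $J$ and $J+n$.

If $a\notin J+n\Z$, then $[a,a+n]$ meets only one translate $J'$ of $J$, and
it contains $J'$. The factors of $\sigma_a$ with $b\in J'$ have product
$\ph(p_a+\ell_{\tau i_a}(p_{J'}))$.

In both statements a factor is omitted if its colour does not occur in $J$.
\end{lemma}

\begin{proof}
Suppose that $a<a'\le b'<b\le a+n$, with $i_b=\tau i_a$ and
$i_{b'}=\tau i_{a'}$. By \eqref{eqform} and the $\tau$-invariance of the inner
product, $\omega(p_a+p_b,p_{a'}+p_{b'})=0$. So the factors of such nested
pairs commute.

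In $\Theta J$ we may therefore take first the pairs with $b\in J$, then those
with $b$ between $J$ and $J+n$, and finally those with $b\in J+n$. Within each
group we may order by $a$ or by $b$. The first group gives $\X(p_J)$. The
second gives the middle product, by \eqref{eqprod}. In the third group we have
$b=a'+n$ with $a'\le a$, and on $\mc H$
\[
p_a+p_b=(p_a+h_{i_a})+(p_{a'}+h_{i_{a'}}).
\]
So this group gives $\X(p_J+h)$. The second statement is again
\eqref{eqprod}.
\end{proof}

We call an interval $J$ of at most $n$ integers \emph{compatible} with $[u,v]$
if each translate $J+kn$ is either contained in $[u,v]$ or disjoint from it.

Braid moves can be made on any such interval $J$, and at the same time on all
its translates. The differences within $J$ commute with $h$ and with every
$p_b$ for $b\notin J+n\Z$. So by (F1) the new operators again satisfy
\eqref{eqform} and $p_{a+n}=p_a+2h_{i_a}$.

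\begin{lemma}\label{lemcons}
Let $J$ be compatible with $[u,v]$.
\begin{enumerate}
\item A braid move on $J$ changes $\Theta[u,v]$ only by a scalar.
\item Let $J=\{c-1,c\}$ with $i_{c-1}=i_c=i$, and put $x=p_c-p_{c-1}$. Suppose
that $\eta$ commutes with $h$ and with all $p_b$ for $b\not\equiv c\bmod n$.
Then $\ph_{d_i}(x)^{-1}\eta\,\ph_{d_i}(x)$ commutes with $\Theta[u,v]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lemfact}, the letters of $J$ and of its translates enter
$\Theta[u,v]$ only through the operators $\ell_j$ and $\X$ of the chains
$p_J+kh$, $k\in\Z$. By (F1), a braid move commutes with passing from $p_J$ to
$p_J+kh$. Part (1) now follows from (F1) and Lemma \ref{lemX}.

In the situation of (2) we have $\ell_i(p_J)=\ph(x)^{-1}p_{c-1}\ph(x)$. If
$\tau i=i$, then \eqref{eqhex} gives
$\X(p_J)=\ph(x)^{-1}\ph_{2d_i}(2p_{c-1})\ph(x)$. Otherwise $\X(p_J)=1$. The
same holds for all chains $p_J+kh$, with the same $x$. Moreover $x$ commutes
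with $h$ and with all letters outside $J+n\Z$. Hence
$\Theta[u,v]=\ph(x)^{-1}\Theta'\ph(x)$, where $\Theta'$ involves only $h$ and
the $p_b$ with $b\not\equiv c$. This $\Theta'$ commutes with $\eta$.
\end{proof}

By part (1), a change of the two reduced words multiplies $\Theta[1,N]$,
$\Theta[1,kn]$ and $\Theta[N+1,N+kn]$ by scalars. Choosing words as in
\eqref{eqgap} and using part (2), we obtain for all $k\geq1$
\begin{equation}\label{eqcons}
f_i\ \text{commutes with}\ \Theta[1,kn],\qquad
e_i^\circ\ \text{commutes with}\ \Theta[N+1,N+kn].
\end{equation}
The operators $K_i$ commute with every sweep.

\begin{lemma}\label{leme}
The positive self-adjoint operator $\Theta[1,N]^{-1}e_i^\circ\,\Theta[1,N]$
realizes the sum \eqref{eqe}, by the rules \eqref{eqsum}. From now on it is
denoted by $e_i$.
\end{lemma}

\begin{proof}
The operator does not depend on the words, so we may take $i_1=i_n=i$. By
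Lemma \ref{lemcons}(2), $e_i^\circ$ commutes with $\Theta[2,N]$. It remains to
conjugate $e_i^\circ=e^Y+e^{Y+x}$ by $\sigma_1$, where $Y=Y_i'$ and
$x=p_{n+1}-p_n$.

Write $x_b=p_1+p_b$ for $1\le b\le n+1$ and $i_b=\tau i$. The conjugations by
$\ph_m(x_b)$ act in order of decreasing $b$. In each case $\omega(Y,x_b)=m$,
so $e^Y$ is replaced by $e^Y+e^{Y+x_b}$. For $b<n$ and $b<b'\le n$, equation
\eqref{eqform} gives
\[
\omega(Y+x,x_b)=0,\qquad \omega(Y+x_{b'},x_b)=0.
\]
So these conjugations leave the other terms unchanged.

The indices $b=n+1$ and $b=n$ occur only if $\tau i=i$. Then
\[
\omega(Y+x,x_{n+1})=0,\qquad\omega(Y+x,x_n)=-d_i,\qquad
Y+x_{n+1}=(Y+x)+x_n .
\]
By the second rule in \eqref{eqsum}, the term $e^{Y+x_{n+1}}$ created by the
first conjugation is absorbed in the next one. In all cases the result is
$e_i^\circ+\sum_{b\le n}e^{k_i+p_b}$, which is \eqref{eqe}.
\end{proof}

We now fix the words so that $i_{a+N}=i_a^*$ for all $a$. Then any $N$
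consecutive letters form a reduced word for $w_0$. Let $\ph_s=\ph_{m_s}(x_s)$,
$s=1,2,\dots$, be the factors of $\sigma_1,\sigma_2,\dots$ in their order. Put
$\Omega_s=\ph_s\cdots\ph_1$ and $\Omega_0=1$.

\begin{lemma}\label{lembound}
For every $\psi\in\mc S$ we have
\begin{equation}\label{eqfinite}
\sum_{s\ge1}\ip{\Omega_{s-1}\psi}{L_{m_s}(x_s)\,\Omega_{s-1}\psi}<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Fix $c\in[1,n]$. The span of the $p_a$ meets the radical of $\Lambda$
trivially. So there is an $\eta\in\Lambda$ that commutes with $h$, such that
$\omega(\eta,p_b)$ equals $d_{i_c}$ for $b\equiv c$ and vanishes otherwise.
Then $\eta\in\Lambda^\tau$. Moreover $\omega(\eta,x_s)=m_s$ if $x_s$ involves
a letter congruent to $c$, and $\omega(\eta,x_s)=0$ otherwise.

Put $\psi'=\Theta[1,c]\psi$ and $\Theta=\Theta[c+1,c+kn]$. By \eqref{eqkick},
\begin{equation}\label{eqgain}
\ip{\Theta\psi'}{\eta\,\Theta\psi'}-\ip{\psi'}{\eta\,\psi'}
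\end{equation}
is the sum of those terms of \eqref{eqfinite} which belong to a factor of
$\Theta$ and involve a letter congruent to $c$.

Apply braid moves to the reduced word on $[c-N,c-1]$ until it ends with $i_c$.
These moves commute with $\eta$. By Lemma \ref{lemcons}(1) they change
$\Theta$ only by a scalar. Let $x$ be the difference of $p_c$ and the new
letter at $c-1$. By Lemma \ref{lemcons}(2) the operator
\[
\ph(x)^{-1}\eta\,\ph(x)=\eta+L_{d_{i_c}}(x)
\]
commutes with $\Theta$. Since $L>0$, the quantity \eqref{eqgain} is at most
$\ip{\psi'}{L_{d_{i_c}}(x)\psi'}$. This bound is finite and does not depend on
$k$. We finish by letting $k\to\infty$ and summing over $c$.
\end{proof}

\section{The Plancherel theorem}\label{sec6}

Let $\fa^\tau_+=\{\nu\in\fa^\tau\mid(\nu,\alpha_i)>0\text{ for all }i\}$. We
regard the direct integral over this cone as a subspace of $\mc H$, by means
of \eqref{eqfree}.

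\begin{theo}\label{thmain}
Let $\g$ be a simple Lie algebra, let $\tau$ be a diagram automorphism with
$\tau^2=1$, and let $\hbar>0$. The strong limit
\[
\Omega=\lim_{a\to\infty}\sigma_a\cdots\sigma_2\sigma_1
\]
exists and is a unitary operator
\[
\Omega\colon L^2_q(G/K)\longrightarrow\int_{\fa^\tau_+}^\oplus\mc P_\nu\,d\nu .
\]
It intertwines the self-adjoint generators $e_i,f_i,K_i$ with the
corresponding generators of the positive representations. Hence it is an
isomorphism of representations of the modular double.
\end{theo}

\begin{proof}
Put $\beta_i=\alpha_i+\alpha_{\tau i}$. As $i$ runs over the $\tau$-orbits in
$I$, these vectors are simple roots for a finite reflection group on
$\fa^\tau$, namely the centralizer of $\tau$ in the Weyl group.

Let $M$ be the number of factors in $\Theta[1,n]$. If $x_s=p_a+p_b$ with
$i_a=i$, then \eqref{eqform} gives
\[
\omega(x_s,h(\lambda))=(\beta_i,\lambda),\qquad x_{s+M}=x_s+2h(\beta_i).
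\]
Every $\beta_i$ occurs. By Lemma \ref{lembound} we may apply Proposition
\ref{propscat} with $\fb=\fa^\tau$. It shows that $\Omega_s$ converges
strongly to an isometry $\Omega$, whose range is the spectral subspace on
which all $h(\beta_i)$ are negative. This subspace is the direct integral over
$\fa^\tau_+$.

By \eqref{eqcons} and Lemma \ref{leme} we have, for all real $y$ and all
$k\ge1$,
\[
\Theta[1,kn]\,f_i^{\,iy}=f_i^{\,iy}\,\Theta[1,kn],\qquad
\Theta[1,N+kn]\,e_i^{\,iy}=(e_i^\circ)^{iy}\,\Theta[1,N+kn].
\]
Both products tend to $\Omega$ as $k\to\infty$. Hence $\Omega$ intertwines
$f_i$ with $f_i$ and $e_i$ with $e_i^\circ$. It also commutes with $K_i$. The
theorem now follows from \eqref{eqfree}.
\end{proof}

\appendix

\section{Braid invariance of $\X$}\label{appA}

Here we prove Lemma \ref{lemX}. Let $t$ be a chain of type $(i,j,i,\dots)$ to
which a braid move applies, and let $\tilde t$ be the new chain.

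Suppose first that $\tau$ does not fix both $i$ and $j$. Then $\g$ is simply
laced, and there are three cases.
\begin{itemize}
\item If $\tau$ maps neither colour into $\{i,j\}$, then $\X=1$.
\item If $\tau$ fixes one colour, say $k$, then
$\X(t)=\ph_{2d_k}(2\ell_k(t))$ by \eqref{eqhex}, and (F1) applies.
\item Let $\tau i=j$. If the two letters commute, then $\X=\ph(t_1+t_2)$ for
both chains. Otherwise $\X(t)=\ph(t_2+t_3)\ph(t_1+t_2)$, and the two factors
commute. The new chain is obtained by conjugating $(t_2+x,t_1,t_2)$ with
$\ph(x)$, where $x=t_3-t_1$. Therefore $\tilde t_1+\tilde t_2=t_2+t_3$ and
$\tilde t_2+\tilde t_3=t_1+t_2$.
\end{itemize}

In the remaining case $\tau$ fixes $i$ and $j$, and we use a folded cluster
structure. A \emph{seed} is a basis $(x_a)$ of a space with a skew form,
together with multipliers $m_a$, such that
$\epsilon_{ab}=\omega(x_a,x_b)/m_b$ is an integer whenever $x_b$ is not
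frozen. Mutation at $x_b$ replaces $x_b$ by $-x_b$, and every other $x_a$ by
\[
\ph_{m_b}(x_b)^{-1}\big(x_a+\max(-\epsilon_{ab},0)\,x_b\big)\,\ph_{m_b}(x_b).
\]
Replacing $L(x)$ by $\log(1+e^x)$ in \eqref{eqkick} gives the classical
mutation. We use the following theorem \cite{FG2}, \cite{KN}, \cite{Nak}:
\emph{two sequences of mutations that induce the same classical transformation
lead to the same Weyl system.}

Adjoin commuting vectors $h_i,h_j$ with
$\omega(t_a,h_k)=(\alpha_{i_a},\alpha_k)$. Start from the word
$(t_1,\dots,t_l)$. Change the first letter $t_1$ into a negative letter
$-t_1$, and move it to the right past all positive letters. Repeat this with
$t_2,t_3,\dots$, until the word is $(-t_l,\dots,-t_1)$.

To each intermediate word we attach a seed. If $s_1,\dots,s_r$ are its letters
of colour $k$ from left to right, then the basis vectors of that colour are
\[
2s_1,\quad s_2-s_1,\quad\dots,\quad s_r-s_{r-1},\quad h_k-s_r .
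\]
The first has multiplier $2d_k$, the others have multiplier $d_k$, and the
last is frozen.

We claim that changing the sign of $t_a$ is the mutation at $x=2t_a$, and that
moving $-t_a$ past a letter $t_b$ of the same colour is the mutation at
$x=t_a+t_b$. Let $k$ be the colour of $t_a$. Then $\omega(s,x)=0$ for a letter
$s$ to the left of the moving letters. If $s$ is a letter of colour $k'$ to
their right, or $s=h_{k'}$, then $\omega(s,x)=-2(\alpha_{k'},\alpha_k)$. For
the two exchanged letters we have $\omega(s,x)=-d_k$. So $\epsilon$ is
negative only for the neighbours of $x$ of the same colour, and the mutation
formula turns these into the basis vectors of the new word. This proves the
claim. Moving $-t_a$ past a letter of the other colour changes nothing. The
product of the dilogarithms in this sequence of mutations is $\X(t)$.

Now place the mirror image of the word, with opposite signs, to its left. This
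gives a reduced double word for the rank two root subsystem, whose seed is
described in \cite{FG1}. The vectors $2s_1$ are its central coordinates. Each
of our mutations, and each mutation in a braid move, is the restriction to the
mirror symmetric locus of the mutations at a vertex and at its mirror image.
This is the usual folding of seeds, cf.\ \cite{FST}. It applies because no
coordinate is joined to a vertex and to its mirror image by arrows of opposite
direction.

By \cite{FG1}, these classical moves preserve the product in the adjoint group
of the elementary factors of the double word. For a reduced double word the
product determines the coordinates. Consequently the braid move, performed
before or after the sequence above, gives the same classical transformation.
The quoted theorem now yields
\[
\X(t)^{-1}v\,\X(t)=\X(\tilde t)^{-1}v\,\X(\tilde t)\qquad
\text{for }v=\tilde t_1,\dots,\tilde t_l,h_i,h_j .
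\]

So $\X(\tilde t)\X(t)^{-1}$ is a continuous function of the centre of the
chain $t$, and it commutes with $h_i$ and $h_j$. To see that it is constant,
it suffices to show that no nonzero $v=\sum c_at_a$ commutes with all $t_b$
and $h_k$. For such a $v$ we have $\sum c_a\alpha_{i_a}=0$, and hence
\[
0=\omega(v,t_b)=\Big(\alpha_{i_b},\ c_b\alpha_{i_b}
 +2\sum_{a<b}c_a\alpha_{i_a}\Big)
\]
for all $b$. By induction all $c_b$ vanish. This completes the proof.

\section{The limit behaviour of $\Omega_s$}\label{appB}

Let $\fb$ be a Euclidean space with a basis $(\beta_j)$ of simple roots for a
finite reflection group $W$. Consider an irreducible Weyl system that contains
commuting operators $h(\lambda)$, linear in $\lambda\in\fb$, and vectors
$x_1,x_2,\dots$ with
\[
\omega(x_s,h(\lambda))=(\beta_{j(s)},\lambda),\qquad
x_{s+M}=x_s+2h(\beta_{j(s)}).
\]
We assume that $j(s)$ and $m_s>0$ are $M$-periodic and that every $j$ occurs.
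As before, $\ph_s=\ph_{m_s}(x_s)$ and $\Omega_s=\ph_s\cdots\ph_1$. Let $P$ be
the spectral projection on which all $h(\beta_j)$ are negative.

\begin{prop}\label{propscat}
If \eqref{eqfinite} holds for all $\psi\in\mc S$, then $\Omega_s$ converges
strongly to an isometry with the same range as $P$.
\end{prop}

\subsection{Preparations}
Choose commuting vectors $u(\lambda)$ with
$\omega(u(\lambda),h(\mu))=(\lambda,\mu)$. The Hilbert space becomes
$L^2(\fb)\otimes\mc H_1$. Here $u$ is the position operator and $h$ is a
multiple of the momentum operator. The vectors commuting with $u$ and $h$ act
irreducibly on $\mc H_1$. Writing $u_j=u(\beta_j)$, we have
\[
x_s=u_{j(s)}+h(\lambda_s)+v_s,
\]
where $\lambda_s\in\fb$ and $v_s$ acts on $\mc H_1$.

Let $T$ be the Gaussian unitary function of $h$ with $T^{-1}uT=u+2h$. It is a
free Schr\"odinger propagator, it commutes with $W$, and
$T^{-1}x_sT=x_{s+M}$. Fix $\psi\in\mc S$. For $t\in\Z_{\ge0}$ and
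$1\le s\le M$ put
\[
\psi_t=(T\Omega_M)^t\psi=T^t\Omega_{tM}\psi,\qquad
\psi_{t,s}=\Omega_{s-1}\psi_t .
\]
The hypothesis \eqref{eqfinite} says that
\begin{equation}\label{eqhyp}
\sum_{t,s}\|L(x_s)^{1/2}\psi_{t,s}\|^2<\infty .
\end{equation}

We write $g=e^{-\delta(h,h)}$ with $\delta>0$. We write $Q$ for the projection
of $\mc H_1$ onto the span of finitely many Hermite functions. Finally
$\mathbf 1$ is the indicator function of the chamber
$\{u_j<0\text{ for all }j\}$.

\subsection{Tightness}
Let $v$ commute with $h$, and let $|v|\le1$ in a fixed norm. The numbers
$\omega(v,x_s)$ are periodic in $s$, so they are $O(|v|)$. We have
\[
\ph_s^{-1}e^{iv}\ph_s-e^{iv}=e^{iv/2}F(x_s)e^{iv/2},\qquad
F(x)=\frac{\ph(x+a)}{\ph(x-a)}-1,
\]
with a real number $a=O(|v|)$. By \eqref{eqest}, $|F(x)|\le C|v|L(x)$, and the
shifts of $x_s$ caused by $e^{iv/2}$ change $L$ by a bounded factor. Summing
over $s$ and using \eqref{eqfinite}, we find
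\[
\sup_s|\ip{\Omega_s\psi}{(1-e^{iv})\Omega_s\psi}|\le C|v| .
\]
Hence $e^{iv}\to1$ as $v\to0$, uniformly on the vectors $\Omega_s\psi$.

The operator $g$ is an average of such $e^{iv}$, so $g\to1$ uniformly on these
vectors as $\delta\to0$. The same is true for the product of a Gaussian in the
positions and a Gaussian in the momenta of $\mc H_1$, and this product is
compact on $\mc H_1$. It follows that for each $\epsilon>0$ we can choose
$\delta$ and $Q$ such that
\begin{equation}\label{eqtight}
\sup_s\|(1-g^4Q)\Omega_s\psi\|<\epsilon .
\end{equation}

\subsection{Two square-summability estimates}
Put $\rho_j=\min(1,e^{u_j})$. We claim that for all $\delta$ and $Q$
\begin{equation}\label{eqsm1}
\sum_t\|\rho_j\,gQ\psi_t\|^2<\infty .
\end{equation}
Choose $s\le M$ with $j(s)=j$. The operator $\rho_jgQ(1+e^{-x_s/2})$ is
bounded. Indeed, $Qe^{-v_s/2}$ is bounded, $ge^{-h(\lambda_s)/2}$ is
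convolution with a Gaussian, and $\rho_je^{-u_j/2}\le1$. By \eqref{eqest} we
have $(1+e^{-x/2})^{-2}\le C\min(1,L(x))$. Therefore
\[
\|\rho_jgQ\psi_t\|\le C\|L(x_s)^{1/2}\psi_{t,s}\|+C\|\psi_{t,s}-\psi_t\| .
\]
Both terms are square-summable in $t$, by \eqref{eqhyp} and the bound
$|\ph-1|^2\le CL$. This proves \eqref{eqsm1}.

Let $A$ be the projection onto the functions of $u$ that are antisymmetric
under $W$. We claim that
\begin{equation}\label{eqsm2}
\sum_t\|(1+u_j^2)^{-1}gT^t\chi\|^2\le C\|\chi\|^2\qquad\text{if }A\chi=\chi .
\end{equation}
Such a $\chi$ is odd in the direction of $\beta_j$. In the orthogonal
directions $gT^t$ is a contraction, so it suffices to treat one variable $y$.
There
\[
(gT^t\chi)(y)=\int_0^\infty\sin(ky)\,e^{\pm ictk^2}e^{-\delta'k^2}f(k)\,dk,
\]
where $f$ is the sine transform of $\chi$. Substitute $E=k^2$, periodize in
$E$, and apply Parseval's identity for Fourier series. This gives
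\[
\sum_t|(gT^t\chi)(y)|^2\le C\int_0^\infty(1+k^2)^2e^{-2\delta'k^2}
\frac{\sin^2(ky)}{k}\,|f(k)|^2\,dk\le Cy^2\|\chi\|^2 .
\]
Integration against $(1+y^2)^{-2}$ proves \eqref{eqsm2}.

\subsection{Comparison with free motion}
Put $Z=Qg^2\mathbf 1g^2$, and let $A\chi=\chi$. The increment of
$\ip{T^t\chi}{Z\psi_t}$ from $t$ to $t+1$ equals
\begin{equation}\label{eqincr}
\sum_{s=1}^M\ip{T^{-1}ZT^{t+1}\chi}{(\ph_s-1)\psi_{t,s}}
+\ip{T^t\chi}{(T^{-1}ZT-Z)\psi_t}.
\end{equation}

Consider the $s$-th term of the sum, and put $j=j(s)$. By \eqref{eqest} we
have $|\ph(x)-1|\le Ce^{\gamma x/2}L(x)^{1/2}$. The operator
$e^{\gamma x_s/2}T^{-1}Qg^2e^{-\gamma u_j/2}$ is bounded, because $T^{-1}g^2$
has a decaying Gaussian kernel. The operator
$e^{\gamma u_j/2}\mathbf 1g(1+u_j^2)$ is bounded as well. So this term is at
most
\[
C\,\|(1+u_j^2)^{-1}gT^{t+1}\chi\|\;\|L(x_s)^{1/2}\psi_{t,s}\| .
\]

For the last term we write $T^{-1}ZT-Z=QgDg$, with
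$D=T^{-1}g\mathbf 1gT-g\mathbf 1g$. The kernel of $D$ has the form
\[
D(u,u')=\int_\fb\Gamma(u-y,y-u')\,\mathbf 1(y)\,dy,\qquad
|\Gamma(y,y')|\le Ce^{-c|y|^2-c|y'|^2}.
\]
Since $T^{-1}g^2T=g^2$, the same integral without $\mathbf 1(y)$ vanishes. We
may therefore replace $\mathbf 1(y)$ by $\mathbf 1(y)-\mathbf 1(u)$. This
difference vanishes unless the segment from $u$ to $y$ meets a wall. Hence
\[
|D(u,u')|\le Ce^{-c|u-u'|^2}\sum_je^{-cu_j^2-cu_j'^2}.
\]
By Young's inequality the last term of \eqref{eqincr} is at most
\[
C\sum_j\|(1+u_j^2)^{-1}gT^t\chi\|\;\|\rho_jgQ\psi_t\| .
\]

Now apply the Cauchy--Schwarz inequality together with \eqref{eqhyp},
\eqref{eqsm1} and \eqref{eqsm2}. The sum of the absolute values of
\eqref{eqincr} over $t\ge t_0$ is then at most $\epsilon(t_0)\|\chi\|$, where
$\epsilon(t_0)\to0$ and $\epsilon(t_0)$ does not depend on $\chi$. Therefore
$T^{-t}AZ\psi_t$ converges in norm to some vector $\chi_\infty$.

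\subsection{Convergence}
We have $1-\mathbf 1\le\sum_j\rho_j$. So \eqref{eqsm1}, applied to $g^2$ and
to $g^4$, shows that the vectors $Z\psi_t$, $g^4Q\psi_t$ and
$\mathbf 1g^4Q\psi_t$ differ by terms tending to zero. A function $f$
supported in the chamber satisfies $f=|W|\,\mathbf 1Af$. It follows that
\[
g^4Q\psi_t-|W|\,\mathbf 1\,T^t\chi_\infty\to0 .
\]
The operator $T^{-t}\mathbf 1T^t$ is the indicator function of the chamber
evaluated at $h+u/2t$, and it converges strongly to $P$. Since $T$ commutes
with $g$ and $Q$, we obtain
\[
g^4Q\,\Omega_{tM}\psi\to|W|\,P\chi_\infty .
\]
By \eqref{eqtight}, the sequence $\Omega_{tM}\psi$ itself converges to a
vector in the range of $P$. By \eqref{eqfinite} we have
$\|\Omega_s\psi-\Omega_{s-1}\psi\|\to0$, so the whole sequence
$\Omega_s\psi$ converges. As $\mc S$ is dense, $\Omega_s$ converges strongly
to an isometry $\Omega$ with $P\Omega=\Omega$.

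\subsection{The range}
Let $\chi\in\mc S$ have compact spectral support for $h$ inside the open
chamber, so that $h(\beta_j)\le-\delta<0$ on it for all $j$. For $s\le M$, the
operator $x_{s+tM}=x_s+2th(\beta_{j(s)})$ is the position of a free particle
at time $t$. By non-stationary phase \cite[Theorem XI.14]{RS}, the spectral
component of $\chi$ on which $x_{s+tM}>-\delta t$ has norm $O(t^{-2})$. On the
complementary component $\ph_{s+tM}-1$ is $O(e^{-ct})$, by \eqref{eqest}.

Thus $\sum_s\|(\ph_s^{-1}-1)\chi\|<\infty$, and $\Omega_s^{-1}\chi$ converges
to a vector $\psi$. This vector satisfies $\Omega\psi=\chi$. Such $\chi$ are
dense in the range of $P$, and the range of $\Omega$ is closed. This proves
Proposition \ref{propscat}.

\end{document}
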